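\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\hAut}{hAut}
\DeclareMathOperator{\Map}{Map}

\begin{document}

\title[Manifolds with a fixed infinite fundamental group]{Manifolds with a fixed infinite fundamental group are unclassifiable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finitely presented group. We study the algorithmic classification of spaces whose fundamental group is known to be $G$. We show that every finite complex with fundamental group $G$ can be recognized up to homotopy equivalence, among such complexes, if and only if $G$ is finite. This answers a question of Nabutovsky and Weinberger. For infinite $G$, the proof writes a pair of representations of a wild quiver into the Whitehead products of a $4$-complex.

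As a consequence, for every infinite $G$ and every $m\geq 10$, no algorithm decides whether two closed $m$-manifolds with fundamental group $G$ are homeomorphic, diffeomorphic, or homotopy equivalent. These problems are solvable for simply connected manifolds, and they become unsolvable already for $G=\Z$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The fundamental group is the classical obstacle to classifying manifolds by an algorithm. Markov \cite{Mar58} showed that the homeomorphism problem is unsolvable in dimensions at least four, and Novikov showed that in dimensions at least five even the sphere cannot be recognized (see \cite{VKF74} and the survey \cite{Poo14}). Both proofs construct manifolds whose fundamental groups cannot be identified. The recent undecidability theorems for differential graded algebras in \cite{MR26} also rest on triviality problems for groups and algebras.

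For simply connected spaces the picture is very different. Brown \cite{Bro57} showed that their Postnikov towers are computable. Combining this with work of Sullivan, Wilkerson, Grunewald and Segal \cite{Sul77,Wil76,GS80}, Nabutovsky and Weinberger \cite{NW99} showed that every simply connected manifold of dimension at least five can be recognized among simply connected manifolds.

This suggests fixing the fundamental group $G$ in advance. As reported in \cite{NW99}, Barden speculated that identifying the fundamental group might be the only obstacle. Nabutovsky and Weinberger disproved this using specially constructed groups, with an unsolvable word problem or with noncomputable homology. In a footnote preceding their Theorem~2, they asked how the algorithmic nature of homotopy theory with a given fundamental group depends on that group. They regarded finite groups as presenting little difficulty, and added that ``even free abelian groups would reward a careful analysis.'' To our knowledge, the question has remained open even for $G=\Z$. We answer it for all groups.

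\begin{theorem}[\emph{cf.} Theorems \ref{thm:complexes} and \ref{thm:finite}]\label{thm:A}
For a finitely presented group $G$, the following are equivalent.
\begin{enumerate}
\item The group $G$ is finite.
\item Every finite complex with fundamental group $G$ is recognizable up to homotopy equivalence among finite complexes with fundamental group $G$.
\item Statement (2) holds for complexes of dimension at most five.
\end{enumerate}
\end{theorem}

Thus no algorithmic property of an infinite group, however strong, makes the classification solvable. The same examples show that manifolds cannot be classified either.

\begin{theorem}[\emph{cf.} Theorem \ref{thm:manifolds}]\label{thm:B}
Let $G$ be an infinite finitely presented group and let $m\geq 10$. There is a closed smooth $m$-manifold $M$ with fundamental group $G$ such that no algorithm decides whether a given closed smooth $m$-manifold with fundamental group $G$ is homeomorphic to $M$. The same holds for diffeomorphism, PL homeomorphism, and homotopy equivalence.
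\end{theorem}

There is a parallel dichotomy for maps. Filakovsk\'y and Vok\v{r}\'inek \cite{FV20} gave an algorithm deciding whether two maps into a simply connected finite complex are homotopic.

\begin{theorem}[\emph{cf.} Theorem \ref{thm:maps}]\label{thm:C}
Let $G$ be a finitely presented group. Homotopy of maps from simply connected finite complexes to finite complexes with fundamental group $G$ is decidable if and only if $G$ is finite.
\end{theorem}

Our strategy shares the broad idea of transferring a hard algebraic problem to topology with the proof by Grevstad and May \cite{GM25} that equivariant Eilenberg--MacLane modules are wild. They trace the wildness to a small algebra $k[c]/(c^n)$ coming from the group. They write representations of a wild quiver into complexes over it, and recover a map of representations from any map of complexes by a retraction $\Delta$ that need not be natural \cite[Sections 3.1 and 5.2]{GM25}. A splitting argument then carries the result to larger groups \cite[Section 6.3]{GM25}.

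Our argument has analogous steps for free actions of an infinite group. Our element $c\in\Z G$ is the Laplacian of a Cayley graph. In place of a splitting we use $\Z[c]$-linear maps $\Z G\to\Q[c]/(c^N)$, which exist for every $N$ when $G$ is infinite. In particular $G$ need not have an element of infinite order. The quiver representations go into Whitehead products rather than differentials. This gives access to the tensor product of two representations, and so to two independent powers of $c$, which serve as the counters of a machine.

Several ingredients have precedents elsewhere. Anick \cite{Ani85} used complexes built from Whitehead products to prove undecidability results about loop space homology, and \v{C}adek et al.\ \cite{CKMVW14} used them to show that the extension problem is undecidable. The reduction of a machine to two counters is due to Minsky \cite{Min67}. Its use in algebra, including the use of recursively inseparable sets, goes back to Gurevich, Kharlampovich and Slobodskoi \cite{Gur66,Kha81,Slo81}. Lemma~\ref{lem:laplacian} is a form of the surjectivity of the Laplacian on infinite graphs \cite{CCD12}.

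We do not know whether the dimensions five and ten are optimal. For nontrivial finite groups our positive results concern homotopy theory only, and we do not treat the homeomorphism problem.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects background on decision problems, Whitehead products and thickenings. In Section~\ref{sec:tensor} we construct an unsolvable linear problem over the group ring of any infinite finitely generated group. We realize it by cell complexes in Section~\ref{sec:complexes}, where we also treat finite groups. Sections~\ref{sec:manifolds} and~\ref{sec:maps} deal with manifolds and with maps.

\subsection*{Notation and conventions}
We write $\N=\{0,1,2,\dots\}$. Complexes are connected CW complexes, based at a vertex, and $\wt X$ is the universal cover of $X$. An algorithm receives a complex as a finite simplicial complex, a smooth manifold as a smooth triangulation, and a map as a simplicial map on a subdivision. Throughout, $R=\Z[c]$ is a polynomial ring and $R_N=\Q[c]/(c^N)$.

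\section{Preliminaries}\label{sec:prelim}

\subsection{Decision problems}

\begin{definition}[Recognizable]
Let $\mathcal C$ be a class of finite complexes with an equivalence relation. A member $X$ is \emph{recognizable} in $\mathcal C$ if some algorithm, given a complex that is promised to lie in $\mathcal C$, decides whether it is equivalent to $X$. The algorithm may depend on $X$.
\end{definition}

If one member is unrecognizable, then no algorithm decides the equivalence relation on pairs.

\begin{definition}[Register machine]
A \emph{register machine} has finitely many registers holding natural numbers, and finitely many states. These include an initial state $q_0$ and two halting states $q_+$ and $q_-$. Each nonhalting state carries one instruction, of one of two kinds:
\begin{enumerate}
\item add one to register $i$ and go to state $q'$;
\item if register $i$ is positive, subtract one from it and go to $q'$, and otherwise go to $q''$.
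\end{enumerate}
\end{definition}

Register machines compute all partial recursive functions \cite[Chapter 11]{Min67}. We fix one which, started with $n$ in its first register and zero in the others, simulates the $n$th Turing machine on input $n$. It halts in $q_+$ if the output is $0$ and in $q_-$ if the output is $1$. Let $S_\pm$ be the set of $n$ for which it halts in $q_\pm$. By the usual diagonal argument, $S_+$ and $S_-$ are \emph{recursively inseparable}: no computable set contains $S_+$ and is disjoint from $S_-$.

\subsection{Whitehead products}
For $i,j\geq2$, the Whitehead product $\pi_iX\times\pi_jX\to\pi_{i+j-1}X$ is natural, bilinear and $\pi_1X$-equivariant. Its values have zero Hurewicz image in $\wt X$. It is symmetric when one argument lies in $\pi_2X$, and for $a,b,e\in\pi_2X$ the Jacobi identity reads
\begin{equation}\label{eq:jacobi}
[[a,b],e]+[[b,e],a]+[[e,a],b]=0.
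\end{equation}
See \cite[Chapter X]{Whi78}. Quillen proved that every positively graded rational Lie algebra, with no finiteness condition, is the homotopy Lie algebra of a simply connected space. We need the following case.

\begin{theorem}[{\cite[Theorem I and its corollary]{Qui69}}]\label{thm:quillen}
Let $L_2,L_3,L_4$ be rational vector spaces with a symmetric bilinear bracket $L_2\times L_2\to L_3$ and a bilinear bracket $L_3\times L_2\to L_4$ satisfying \eqref{eq:jacobi}. There is a simply connected space $Z$ with $\pi_iZ=L_i$ for $i=2,3,4$, in which these brackets are the Whitehead products.
\end{theorem}

\subsection{Thickenings}

\begin{definition}[Thickening]
A \emph{thickening} of a finite complex $Y$ is a compact smooth manifold $U$, simple homotopy equivalent to $Y$, such that $\partial U$ is connected and $\pi_1\partial U\to\pi_1U$ is an isomorphism.
\end{definition}

In high dimensions, thickenings are classified by their stable tangent bundles. In particular, the following holds.

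\begin{theorem}[{\cite[Section 5]{Wal66}}]\label{thm:wall}
Let $Y$ be a finite complex of dimension $k\geq3$ and let $d\geq2k+1$. Any two parallelizable $d$-dimensional thickenings of $Y$ are diffeomorphic.
\end{theorem}

\section{Tensor products of quiver representations}\label{sec:tensor}

This section is purely algebraic. We work with two representations over $R$ of the quiver with one vertex and $r$ loops, and with a quotient of their tensor product over the path algebra.

\begin{definition}[Marked pair]
A \emph{marked pair} consists of
\begin{enumerate}
\item free $R$-modules $V$ and $W$ with finite bases,
\item $R$-linear endomorphisms $A_1,\dots,A_r$ of $V$ and $B_1,\dots,B_r$ of $W$, and
\item finite subsets $V_0\subset V$ and $W_0\subset W$.
\end{enumerate}
\end{definition}

\begin{definition}[Tensor product of a marked pair]\label{def:T}
A \emph{pointed module} is a right $R$-module $E$ with a distinguished element $1\in E$. Put $V_E=E\otimes_RV$ and $W_E=E\otimes_RW$. The maps $A_k$ and $B_k$ act on the second factors, and we map $V$ to $V_E$ and $W$ to $W_E$ by tensoring with $1$. The abelian group $T(E)$ is the quotient of $V_E\otimes_\Z W_E$ by the relations
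\[
A_kv\otimes w=v\otimes B_kw,\qquad v_0\otimes w=0,\qquad v\otimes w_0=0
\]
for all $v\in V_E$, $w\in W_E$, $v_0\in V_0$, $w_0\in W_0$ and $1\leq k\leq r$.
\end{definition}

The group $T(E)$ is functorial for $R$-linear maps preserving $1$. No ring structure on $E$ is involved.

\begin{example}
Take $V=W=R$, $r=1$, $A_1=c^\mu$, $B_1=c$, and let $V_0$ and $W_0$ be empty. Then $T(R)\cong R$ via $c^a\otimes c^b\mapsto c^{a+\mu b}$. So $c^a\otimes1=1\otimes c^b$ exactly when $a=\mu b$. Moving an exponent across the tensor sign performs a division.
\end{example}

For a group $G$ with generators $g_1,\dots,g_l$, we make $\Z G$ a pointed module by letting $c$ act as right multiplication by the Laplacian
\[
c=\sum_{i=1}^l\,(2-g_i-g_i^{-1}).
\]
The goal of the section is the following.

\begin{theorem}\label{thm:algebra}
There is a marked pair, with basis vectors $x_{q_0}\in V$ and $y_{q_0}\in W$, such that for every infinite finitely generated group $G$ the element
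\[
\omega_n=c^{3^n}x_{q_0}\otimes y_{q_0}\in T(\Z G)
\]
is zero when $n\in S_+$ and has infinite order when $n\in S_-$. The set $W_0$ contains a basis vector of $W$.
\end{theorem}

\subsection{Counter systems}
We first put our machine in a form suited to tensor products.

\begin{definition}[Counter system]
A \emph{counter system} is a finite set $Q$ of states with a finite list of rules. The rules define an undirected graph on the set of \emph{configurations} $(q;a,b)\in Q\times\N^2$. Each rule involves two states $q,q'$, possibly equal, and has one of three types.
\begin{enumerate}
\item A \emph{move} with parameters $i,j\in\N$ joins $(q;a,b+j)$ to $(q';a+i,b)$ for all $a,b$.
\item A \emph{left test} joins $(q;0,b)$ to $(q';0,b)$ for all $b$.
\item A \emph{right test} joins $(q;a,0)$ to $(q';a,0)$ for all $a$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:counter}
There is a counter system with states $q_0$ and $q_+$ such that the connected component $C_n$ of $(q_0;3^n,0)$ has the following properties.
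\begin{enumerate}
\item If $n\in S_+$, then $C_n$ contains $(q_+;a,0)$ for some $a$.
\item If $n\in S_-$, then $C_n$ is finite and contains no configuration with state $q_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q_0$ be the set of states of our register machine, and let $p_1=3,p_2,\dots$ be the odd primes. We record register contents $n_1,n_2,\dots$ at time $e$ by the number $2^ep_1^{n_1}p_2^{n_2}\cdots$. Define a directed graph $\mathcal G$ on $Q_0\times\N$ as follows. An instruction of the first kind at $q$ gives edges
\[
(q,j)\to(q',2p_ij),
\]
and an instruction of the second kind gives edges
\[
(q,p_ij)\to(q',2j),\qquad (q,p_ij+\rho)\to(q'',2p_ij+2\rho)\quad(0<\rho<p_i),
\]
for all $j\in\N$. The directed path starting at $(q_0,3^n)$ is the run of the machine on input $n$.

Suppose this path ends at a vertex $u$ with a halting state. Every vertex has at most one outgoing edge, and halting vertices have none. So the connected component of $u$ consists of the vertices with a directed path to $u$, and contains no other halting vertex. An edge ending at a positive number starts at a positive number whose $2$-adic valuation is smaller by one. Hence the directed paths to $u$ have bounded length. Each vertex has finitely many incoming edges, so the component is finite.

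The edges of $\mathcal G$ come in finitely many families
\[
(q,\mu j+\rho)\to(q',\mu'j+\rho'),\qquad j\in\N,
\]
with $\mu,\mu'\geq1$. For each family, add four new states $s,t,s',t'$ to $Q_0$. Introduce a right test and two moves,
\[
(q;a,0)\sim(s;a,0),\quad (t;a,b)\sim(s;a+\rho,b),\quad (t;a,b+1)\sim(t;a+\mu,b),
\]
the same three rules for $q',s',t',\mu',\rho'$, and a left test $(t;0,b)\sim(t';0,b)$. This is our counter system.

The configuration $(q;\mu j+\rho,0)$ is connected to $(t;\mu j,0)$, and hence to $(t;0,j)$. Likewise $(q';\mu'j+\rho',0)$ is connected to $(t';0,j)$. The left test joins these two paths. Thus every edge $(q,a)\to(q',a')$ of $\mathcal G$ gives a path from $(q;a,0)$ to $(q';a',0)$, which proves (1).

For (2), map configurations to vertices of $\mathcal G$ by $(q;a,b)\mapsto(q,a+b)$ for $q\in Q_0$, by
\[
(s;a,b)\mapsto(q,a+\mu b),\qquad (t;a,b)\mapsto(q,a+\mu b+\rho),
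\]
and by the primed formulas for $s'$ and $t'$. This map has finite fibers. It sends the edges given by left tests to edges of $\mathcal G$, and identifies the two ends of every other edge. So it sends $C_n$ into the component of $(q_0,3^n)$. For $n\in S_-$, that component is finite and has no vertex with state $q_+$.
\end{proof}

\subsection{The marked pair of a counter system}
We now build the marked pair of Theorem~\ref{thm:algebra} from the counter system of Lemma~\ref{lem:counter}. Basis vectors of $V$ are denoted by $x$ and those of $W$ by $y$. Certain pairs $(x,y)$ are declared to be \emph{partners}, and each such pair is labelled by a state.
\begin{enumerate}
\item Each state $q$ contributes $x_q$ and $y_q$, which are partners with label $q$.
\item Each left test $\tau$ between $q$ and $q'$ contributes $x_\tau,x'_\tau,y_\tau$. The pairs $(x_\tau,y_\tau)$ and $(x'_\tau,y_\tau)$ are partners with labels $q$ and $q'$. We put $x_\tau-x'_\tau$ in $V_0$.
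\item Each right test $\tau$ between $q$ and $q'$ contributes $x_\tau,y_\tau,y'_\tau$. The pairs $(x_\tau,y_\tau)$ and $(x_\tau,y'_\tau)$ are partners with labels $q$ and $q'$. We put $y_\tau-y'_\tau$ in $W_0$.
\end{enumerate}
We also put $y_{q_+}$ in $W_0$. Each move contributes one pair $(A_k,B_k)$, and each test contributes two. They are given by
\[
A_kx=c^i\hat x,\qquad B_k\hat y=c^jy,
\]
with all other basis vectors sent to zero, where the data are as follows.
\[
\begin{array}{|l||c|c|c|}
\hline
\text{rule} & (x,y) & (\hat x,\hat y) & (i,j)\\ \hline\hline
\text{move} & (x_q,y_q) & (x_{q'},y_{q'}) & \text{its parameters}\\ \hline
\text{left test }\tau & (x_q,y_q) & (x_\tau,y_\tau) & (0,0)\\
 & (x_{q'},y_{q'}) & (x'_\tau,y_\tau) & (0,0)\\ \hline
\text{right test }\tau & (x_\tau,y_\tau) & (x_q,y_q) & (0,0)\\
 & (x_\tau,y'_\tau) & (x_{q'},y_{q'}) & (0,0)\\ \hline
\end{array}
\]
In every row, $x$ is the only partner of $y$, and $\hat y$ is the only partner of $\hat x$.

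\begin{proposition}\label{prop:polynomial}
If $n\in S_+$, then $\omega_n=0$ in $T(R)$. If $n\in S_-$, then $\omega_n$ has infinite order in $T(R_N)$ for all large $N$.
\end{proposition}

\begin{proof}
Apply the relation $A_kv\otimes w=v\otimes B_kw$ to $v=c^ax$ and $w=c^b\hat y$. For each row of the table this gives
\begin{equation}\label{eq:row}
c^{a+i}\hat x\otimes c^b\hat y=c^ax\otimes c^{b+j}y.
\end{equation}
Assign to a configuration $(q;a,b)$ the element $c^ax_q\otimes c^by_q$ of $T(R)$. We claim that adjacent configurations receive the same element. For a move this is \eqref{eq:row}. For a left test and a right test, respectively, we have
\begin{gather*}
x_q\otimes c^by_q=x_\tau\otimes c^by_\tau=x'_\tau\otimes c^by_\tau=x_{q'}\otimes c^by_{q'},\\
c^ax_q\otimes y_q=c^ax_\tau\otimes y_\tau=c^ax_\tau\otimes y'_\tau=c^ax_{q'}\otimes y_{q'}.
\end{gather*}
So for $n\in S_+$ we have $\omega_n=c^ax_{q_+}\otimes y_{q_+}$ for some $a$. This is zero because $y_{q_+}\in W_0$.

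Now let $n\in S_-$, and let $N$ exceed every counter value in the finite set $C_n$. Define a $\Q$-linear functional $\varphi$ on $V_{R_N}\otimes W_{R_N}$ as follows. For basis vectors $x$ and $y$, put $\varphi(c^ax\otimes c^by)=1$ if $x$ and $y$ are partners with label $q$ and $(q;a,b)\in C_n$. Otherwise put $\varphi(c^ax\otimes c^by)=0$. By the choice of $N$, this description is valid for all $a,b\in\N$.

We check that $\varphi$ respects the relations. Fix a row of the table, and let $v$ and $w$ be powers of $c$ times basis vectors. By the uniqueness of partners noted above, both $\varphi(A_kv\otimes w)$ and $\varphi(v\otimes B_kw)$ vanish unless $v=c^ax$ and $w=c^b\hat y$. In that case the two sides of \eqref{eq:row} describe equal or adjacent configurations, so $\varphi$ agrees on them. Next, $\varphi$ vanishes on $(x_\tau-x'_\tau)\otimes w$ and on $v\otimes(y_\tau-y'_\tau)$ because $C_n$ is closed under the tests. Finally, it vanishes on $v\otimes y_{q_+}$ because the state $q_+$ does not occur in $C_n$. Thus $\varphi$ descends to $T(R_N)$, and $\varphi(\omega_n)=1$.
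\end{proof}

\subsection{Arbitrary infinite groups}
The next lemma is the only place where we use that $G$ is infinite.

\begin{lemma}\label{lem:laplacian}
Let $G$ be an infinite finitely generated group. For every $N\geq1$ there is a map of pointed modules $\delta\colon\Z G\to R_N$.
\end{lemma}

\begin{proof}
Give $\Q G$ the inner product for which $G$ is an orthonormal basis. Then
\[
\langle uc,u\rangle=\sum_i\|u-ug_i\|^2.
\]
If $uc=0$, then $u$ is invariant under right multiplication by $G$. Since $u$ has finite support and $G$ is infinite, $u=0$. So right multiplication by $c$ is injective.

Let $\lambda_0\colon\Q G\to\Q$ be the augmentation. It vanishes on $\Q G\,c$, so $1\notin\Q G\,c$. We may therefore choose linear functionals $\lambda_1,\lambda_2,\dots$ on $\Q G$ inductively, with
\[
\lambda_{k+1}(1)=0,\qquad \lambda_{k+1}(uc)=\lambda_k(u)\quad\text{for all }u\in\Q G.
\]
Put $\delta(u)=\sum_{k<N}\lambda_k(u)c^k$. Then $\delta(1)=1$ and $\delta(uc)=\delta(u)c$.
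\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algebra}]
The maps of pointed modules $R\to\Z G\to R_N$ induce homomorphisms $T(R)\to T(\Z G)\to T(R_N)$ that preserve $\omega_n$. Now apply Proposition~\ref{prop:polynomial}.
\end{proof}

\section{Homotopy type of complexes}\label{sec:complexes}

We now pass from algebra to topology. The two results below together give Theorem~\ref{thm:A}.

\begin{theorem}\label{thm:complexes}
Let $G$ be an infinite finitely presented group. There are a finite simplicial complex $Y$ and a computable sequence of finite simplicial complexes $Y_n$, all of dimension five and with fundamental group $G$, such that
\begin{enumerate}
\item for $n\in S_+$, the complex $Y_n$ is simple homotopy equivalent to $Y$, and
\item for $n\in S_-$, no map $Y_n\to Y$ induces isomorphisms on $\pi_1$ and on $H_2$ and $H_4$ of the universal covers.
\end{enumerate}
In particular, no algorithm decides whether $Y_n$ is homotopy equivalent to $Y$.
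\end{theorem}

\begin{theorem}\label{thm:finite}
Let $G$ be a finite group. Every finite complex with fundamental group $G$ is recognizable up to homotopy equivalence among such complexes.
\end{theorem}

\subsection{The complex of a marked pair}\label{sec:X}
Fix a marked pair and a finite $2$-complex $K$ with fundamental group $G$. Abbreviate $V_{\Z G}$ and $W_{\Z G}$ to $V_G$ and $W_G$. These are free left $\Z G$-modules on which $A_k$ and $B_k$ act $\Z G$-linearly. Let $A_0$ and $B_0$ be the identity maps. Put
\[
X'=\Big(K\times\bigvee_{k=0}^rS^2\Big)\vee\bigvee_xS^2\vee\bigvee_yS^2,
\]
where $x$ and $y$ run over the bases of $V$ and $W$. Then
\[
\pi_2X'=\pi_2K\oplus\Z h_0\oplus\dots\oplus\Z h_r\oplus V_G\oplus W_G,
\]
where the classes $h_k$ come from the spheres in the product and are fixed by $G$.

Form $X$ from $X'$ by attaching $4$-cells along
\[
[h_k,x]-[h_0,A_kx]\qquad\text{and}\qquad[h_k,y]-[h_0,B_ky]
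\]
for $1\leq k\leq r$ and all basis vectors $x$ and $y$. It is a finite $4$-complex with $\pi_1X=G$ and $\pi_2X=\pi_2X'$. The K\"unneth formula gives $H_3(\wt{X'})=0$, so also $H_3(\wt X)=0$. Since $G$ fixes each $h_k$, equivariance and bilinearity show that in $\pi_3X$,
\begin{equation}\label{eq:action}
[h_k,v]=[h_0,A_kv],\qquad[h_k,w]=[h_0,B_kw]\qquad(v\in V_G,\ w\in W_G).
\end{equation}

Let $\gamma_1,\dots,\gamma_s\in\pi_2X$ be the list consisting of $h_0,\dots,h_r$ and the elements of $V_0$ and $W_0$. Define the subgroup
\[
P=\sum_{i=1}^s\,[\gamma_i,\pi_3X]\subset\pi_4X.
\]
We do not close $P$ under the action of $G$.

\begin{proposition}\label{prop:realize}
The formula $v\otimes w\mapsto[[h_0,v],w]$ defines a homomorphism $T(\Z G)\to\pi_4X/P$ whose kernel consists of torsion elements.
\end{proposition}

\begin{proof}
Write $\equiv$ for congruence modulo $P$. Since $[[v,w],h_k]\in P$, the Jacobi identity gives
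\[
[[h_k,v],w]\equiv-[[h_k,w],v]\qquad(0\leq k\leq r).
\]
Together with \eqref{eq:action}, this yields
\begin{align*}
[[h_0,A_kv],w]=[[h_k,v],w]&\equiv-[[h_k,w],v]\\
&=-[[h_0,B_kw],v]\equiv[[h_0,v],B_kw].
\end{align*}
For $w_0\in W_0$ we have $[[h_0,v],w_0]\equiv0$. For $v_0\in V_0$ we have $[[h_0,v_0],w]\equiv-[[h_0,w],v_0]\equiv0$. So the homomorphism is well defined.

To control its kernel we construct a map in the other direction. Put
\begin{align*}
L_2&=\Q h_0\oplus\dots\oplus\Q h_r\oplus(V_G\otimes\Q)\oplus(W_G\otimes\Q),\\
L_3&=(V_G\otimes\Q)\oplus(W_G\otimes\Q),\\
L_4&=T(\Z G)\otimes\Q,
\end{align*}
and write $\overline v$ and $\overline w$ for elements of the two summands of $L_3$. Define
\begin{gather*}
[h_k,v]=[v,h_k]=\overline{A_kv},\qquad[h_k,w]=[w,h_k]=\overline{B_kw},\\
[\overline v,w]=v\otimes w,\qquad[\overline w,v]=-v\otimes w,
\end{gather*}
and let the brackets between all other summands be zero. A double bracket of elements of the summands of $L_2$ can be nonzero only if its entries are an $h_k$, a $v$ and a $w$ in some order. For such a triple, the left side of \eqref{eq:jacobi} is $A_kv\otimes w-v\otimes B_kw=0$. Theorem~\ref{thm:quillen} therefore provides a simply connected space $Z$ realizing these brackets. By the relations of Definition~\ref{def:T}, we have $[L_3,\gamma_i]=0$ for every $i$.

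The cover $\wt{X'}$ is $\wt K\times\bigvee_kS^2$ with spheres $gx$ and $gy$, for $g\in G$, attached at the lifts of the base point. Projecting away the factor $\wt K$ maps it to a wedge of $2$-spheres. So there is a map $\wt{X'}\to Z$ sending the classes $h_k$, $v$ and $w$ to the elements of $L_2$ with the same names. The remaining cells of $\wt X$ are attached along the classes $[h_k,gx]-[h_0,A_kgx]$ and $[h_k,gy]-[h_0,B_kgy]$, which map to zero in $L_3$. Hence the map extends to $F\colon\wt X\to Z$.

By naturality of Whitehead products, $F_*\colon\pi_4X\to L_4$ vanishes on $P$ and sends $[[h_0,v],w]$ to $v\otimes w$. Thus the composite $T(\Z G)\to\pi_4X/P\to L_4$ is rationalization, whose kernel is the torsion subgroup.
\end{proof}

\subsection{A rigid family of complexes}
Next we turn membership in $P$ into a question about homotopy types. For a Whitehead product $\alpha\in\pi_4X$, put
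\[
X(\alpha)=\Big(X\vee\bigvee_{i=1}^sS^3\Big)\cup_{\alpha+\sum_i[\gamma_i,z_i]}e^5,
\]
where $z_i$ is the class of the $i$th $3$-sphere. The new cells lie in dimensions where $\wt X$ has no homology. This lets us extract a self-equivalence $\Delta(f)$ of $X$ from any equivalence $f\colon X(\alpha)\to X(0)$, in the manner of \cite[Section~3.1]{GM25}.

\begin{proposition}\label{prop:rigid}
For a Whitehead product $\alpha\in\pi_4X$, the following are equivalent.
\begin{enumerate}
\item The class $\alpha$ lies in $P$.
\item The complexes $X(\alpha)$ and $X(0)$ are simple homotopy equivalent.
\item Some map $f\colon X(\alpha)\to X(0)$ induces isomorphisms on $\pi_1$ and on $H_2$ and $H_4$ of the universal covers.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume (1), and write $\alpha=\sum_i[\gamma_i,\xi_i]$ with $\xi_i\in\pi_3X$. Let $\theta$ be a cellular self-map of $X\vee\bigvee S^3$ that is the identity on $X$ and sends $z_i$ to $z_i+\xi_i$. It carries the attaching class $\sum_i[\gamma_i,z_i]$ to $\alpha+\sum_i[\gamma_i,z_i]$. A homotopy of an attaching map does not change the simple homotopy type \cite[Section~7]{Coh73}. So we may assume that $\theta$ extends to a map $X(0)\to X(\alpha)$ identifying the open $5$-cells. This map is the identity on $X$, and induces the identity on the cellular chains of the universal covers relative to $\wt X$. It is therefore a simple homotopy equivalence. This proves (2), which clearly implies (3).

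Assume (3), and deform $f$ to a based map. The $5$-cell of $X(\alpha)$ is attached along a sum of Whitehead products, so its lifts to the universal cover are cycles. Hence the inclusion $\iota_\alpha\colon X\to X(\alpha)$ induces isomorphisms on $\pi_1$ and on $H_2$ and $H_4$ of the universal covers. The same holds for $\iota_0$. Collapsing the $3$-spheres kills the attaching class of $X(0)$, and so extends to a retraction $p\colon X(0)\to X$. As $p\iota_0$ is the identity, $p$ also induces isomorphisms on these three groups. Consequently so does
\[
\Delta(f)=p\circ f\circ\iota_\alpha\colon X\to X.
\]
The reduced homology of $\wt X$ is concentrated in degrees $2$ and $4$, so $\Delta(f)$ is a homotopy equivalence by Whitehead's theorem.

Compose $pf$ with a based homotopy inverse of $\Delta(f)$. This gives a map $\psi\colon X(\alpha)\to X$ such that $\psi\iota_\alpha$ is based homotopic to the identity. In $\pi_4X(\alpha)$ we have $\alpha+\sum_i[\gamma_i,z_i]=0$. Applying $\psi_*$ gives $\alpha=-\sum_i[\gamma_i,\psi_*z_i]\in P$.
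\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complexes}]
Build $X$ from the marked pair of Theorem~\ref{thm:algebra}, and put
\[
\alpha_n=[[h_0,c^{3^n}x_{q_0}],y_{q_0}]\in\pi_4X.
\]
By Theorem~\ref{thm:algebra} and Proposition~\ref{prop:realize},
\begin{equation}\label{eq:alpha}
\alpha_n\in P\ \text{ for }n\in S_+,\qquad \alpha_n\notin P\ \text{ for }n\in S_-.
\end{equation}
So $X(\alpha_n)$ and $X(0)$ have properties (1) and (2), by Proposition~\ref{prop:rigid}.

It remains to make the construction effective. Fix a $4$-dimensional simplicial complex simple homotopy equivalent to $X\vee\bigvee S^3$. Fix simplicial representatives in it for the generators of $G$ and for the classes $x_{q_0}$, $y_{q_0}$, $\gamma_i$ and $z_i$. These finitely many choices do not depend on $n$. Sums, negatives, the action of a loop, and Whitehead products are given by composing with fixed maps from spheres to wedges of spheres, so they can be computed on simplicial representatives. We can thus compute from $n$ a simplicial map representing $\alpha_n+\sum_i[\gamma_i,z_i]$, without solving the word problem in $G$. Let $Y_n$ be its simplicial mapping cone, which is simple homotopy equivalent to $X(\alpha_n)$. Define $Y$ in the same way from $\alpha=0$.

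The set of $n$ with $Y_n\simeq Y$ contains $S_+$ and is disjoint from $S_-$, so it is not computable.
\end{proof}

\begin{remark}
The complexes $X(\alpha_n)$ and $X(0)$ all have the same $4$-skeleton, and their universal covers have the same cellular chain complex over $\Z G$. So the problem stays unsolvable when identifications of the fundamental groups and of the equivariant chain complexes are supplied with the input.
\end{remark}

\subsection{Finite groups}
The finite case was anticipated in \cite{NW99}. We deduce it from the simply connected case, using the following two results.

\begin{theorem}[{\cite[first step of the proof of Theorem 1]{NW99}}]\label{thm:NW}
Every simply connected finite complex is recognizable up to homotopy equivalence among simply connected finite complexes.
\end{theorem}

\begin{theorem}[\cite{Sul77,Wil76}]\label{thm:SW}
The group of homotopy classes of self-equivalences of a simply connected finite complex maps onto an arithmetic group with finite kernel. In particular, it has finitely many conjugacy classes of finite subgroups.
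\end{theorem}

\begin{lemma}\label{lem:finiteness}
Let $J$ be a simply connected finite complex and let $G$ be a finite group. The finite complexes $Y$ with $\pi_1Y\cong G$ and $\wt Y\simeq J$ fall into finitely many homotopy types.
\end{lemma}

\begin{proof}
Let $d\geq2$ be at least the dimension of $J$. For a space $Y$, let $Y_{\leq d+1}$ be the Postnikov section with the homotopy groups of $Y$ in degrees at most $d+1$. Put $F=J_{\leq d+1}$. For $Y$ as in the statement, $Y_{\leq d+1}$ fibers over $BG$ with fiber $F$. It is therefore determined by an element of $[BG,B\hAut(F)]$.

This set is finite. Indeed, $\pi_0\hAut(F)\cong\pi_0\hAut(J)$, so by Theorem~\ref{thm:SW} there are finitely many conjugacy classes of homomorphisms $G\to\pi_0\hAut(F)$. Since $\Map(F,F)\simeq\Map(J,F)$, the higher homotopy groups of $B\hAut(F)$ are finitely generated and almost all zero. The cohomology of $G$ in a positive degree with finitely generated coefficients is finite. So obstruction theory gives finitely many maps for each homomorphism.

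It remains to show that $Y_{\leq d+1}$ determines $Y$. Let $e$ be the largest degree in which $Y$ has nonzero cohomology with some local coefficients. The functor $H^e(Y;-)$ is right exact and commutes with direct sums, so $H^e(Y;\Z G)\neq0$. As $G$ is finite, this group is $H^e(\wt Y;\Z)$. Hence $e\leq d$.

Now let $Y'$ be another such complex with $Y_{\leq d+1}\simeq Y'_{\leq d+1}$. The obstructions to lifting $Y\to Y'_{\leq d+1}$ to $Y'$ lie in degrees above $d$, so a lift exists. It induces isomorphisms on homotopy groups in degrees at most $d+1$, and hence on the homology of the universal covers in degrees at most $d$. Both covers have no homology above degree $d$, so the lift is a homotopy equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Let $Y^1$ be the complex to be recognized, and let $J$ be its universal cover. Extend $Y^1$ to a list $Y^1,\dots,Y^l$ representing the distinct homotopy types in Lemma~\ref{lem:finiteness}. This finite list is part of the algorithm.

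Given $Y$ with fundamental group $G$, construct $\wt Y$ by coset enumeration. Use Theorem~\ref{thm:NW} to test whether $\wt Y\simeq J$, and answer no if the test fails. Otherwise search in parallel for a homotopy equivalence between $Y$ and each $Y^i$, by enumerating simplicial maps and homotopies on subdivisions. Exactly one search succeeds. Answer yes if it is the one with $i=1$, and no otherwise.
\end{proof}

\section{Homeomorphism type of manifolds}\label{sec:manifolds}

We obtain manifolds as boundaries of thickenings of the complexes in Theorem~\ref{thm:complexes}.

\begin{theorem}\label{thm:manifolds}
Let $G$ be an infinite finitely presented group and let $m\geq10$. There are closed smooth hypersurfaces $M$ and $M_n$ of $\RR^{m+1}$, all with fundamental group $G$, such that a triangulation of $M_n$ is computable from $n$, and
\begin{enumerate}
\item for $n\in S_+$, the manifold $M_n$ is diffeomorphic to $M$, and
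\item for $n\in S_-$, the manifold $M_n$ is not homotopy equivalent to $M$.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $m+1\geq11$, placing the vertices of $Y_n$ on the moment curve embeds $Y_n$ linearly in $\RR^{m+1}$. Triangulate a large simplex so that a subdivision of $Y_n$ is a subcomplex of its interior. Let $U_n$ be the simplicial neighborhood of this subcomplex in the second barycentric subdivision, and put $M_n=\partial U_n$. These steps are effective. By \cite{Hir62}, the regular neighborhood $U_n$ smoothly triangulates a smooth codimension zero submanifold of $\RR^{m+1}$, with which we identify it. Define $U$ and $M$ from $Y$ in the same way.

The manifold $U_n$ collapses onto $Y_n$, and $U_n\setminus Y_n$ deformation retracts onto $M_n$. By general position, the pair $(U_n,M_n)$ is $(m-5)$-connected, and hence $5$-connected. In particular $M_n$ is connected with fundamental group $G$, and $U_n$ is a parallelizable thickening of $Y_n$.

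If $n\in S_+$, then $U_n$ and $U$ are both parallelizable thickenings of $Y$. They are diffeomorphic by Theorem~\ref{thm:wall}, and so are their boundaries.

Since $Y_n$ has dimension five, its inclusion in $U_n$ deforms to a map $Y_n\to M_n$. By $5$-connectedness, this map and the composite $M\to U\to Y$ induce isomorphisms on $\pi_1$ and on the homology of the universal covers in degrees at most four. A homotopy equivalence $M_n\to M$ would give a composite
\[
Y_n\to M_n\to M\to Y
\]
with the same property. For $n\in S_-$, this contradicts Theorem~\ref{thm:complexes}.
\end{proof}

Homeomorphism and PL homeomorphism lie between diffeomorphism and homotopy equivalence. For each of these four relations, the set of $n$ with $M_n$ equivalent to $M$ therefore separates $S_+$ from $S_-$. This proves Theorem~\ref{thm:B}.

\section{Homotopy classes of maps}\label{sec:maps}

The subgroup $P$ also governs maps from a $4$-manifold to $X$. Let $\Sigma_s$ be the connected sum of $s$ copies of $S^2\times S^2$.

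\begin{theorem}\label{thm:maps}
Let $G$ be a finitely presented group.
\begin{enumerate}
\item If $G$ is infinite, there are a finite $4$-complex $X$ with fundamental group $G$, an integer $s$, and a map $f\colon\Sigma_s\to X$ such that no algorithm decides whether a given map $\Sigma_s\to X$ is homotopic to $f$.
\item If $G$ is finite, there is an algorithm deciding whether two maps from a simply connected finite complex to a finite complex with fundamental group $G$ are homotopic.
\end{enumerate}
\end{theorem}

The manifold $\Sigma_s$ is obtained from a wedge of $2$-spheres $a_i,b_i$ by attaching a $4$-cell along $\sum_i[a_i,b_i]$. For a based map $f\colon\Sigma_s\to X$ and $\alpha\in\pi_4X$, let $f^\alpha$ be the composite of the pinch map $\Sigma_s\to\Sigma_s\vee S^4$ with $f\vee\alpha$. Barcus and Barratt classified the extensions of a map over a cell attached by Whitehead products. Their result specializes as follows.

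\begin{theorem}[\cite{BB58}]\label{thm:BB}
The maps $f^\alpha$ and $f$ are based homotopic if and only if
\[
\alpha\in\sum_i\,[f_*a_i,\pi_3X]+\sum_i\,[f_*b_i,\pi_3X].
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:maps}]
For (1), take $X$, $\gamma_i$ and $\alpha_n$ as in the proof of Theorem~\ref{thm:complexes}. Sending $a_i$ to $\gamma_i$ and $b_i$ to zero kills the attaching class, and so extends to a map $f\colon\Sigma_s\to X$. The subgroup in Theorem~\ref{thm:BB} is then $P$. As before, a simplicial representative of $f^{\alpha_n}$ is computable from $n$.

In a free homotopy from $f$ to $f^{\alpha_n}$, the base point traces a loop $g\in G$. The two maps agree on $\pi_2$, so $g$ fixes every $\gamma_i$. One of the $\gamma_i$ is a basis vector of the free module $W_G$, and hence $g=1$. So the maps are freely homotopic exactly when they are based homotopic, that is, when $\alpha_n\in P$. This is undecidable by \eqref{eq:alpha}.

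For (2), construct the universal cover of the target and lift both maps to it. The maps are homotopic if and only if the first lift is homotopic to one of the finitely many deck translates of the second. Homotopy of maps between finite complexes with simply connected target is decidable by \cite{FV20}.
\end{proof}

\end{document}
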